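\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{Question}{Question}
\theoremstyle{remark}
\newtheorem*{Remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calO}{\mathcal O}
\newcommand{\HH}{{\bf H}}
\newcommand{\EE}{{\bf E}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Hom}{{\rm Hom}}

\begin{document}

\title{Siegel's problem in order three, and non-hypergeometric values of $E$-functions}
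\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which $E$-functions of differential order 3 belong to the algebra generated by the solutions of hypergeometric equations, and we prove that all the others are transcendental over this algebra. The irreducible case answers a question of Fres\'an and Jossen. We also give a negative answer to the numerical version of Siegel's problem: for instance, $\int_0^1 e^uJ_0(u)\,du$ is transcendental over the field generated by the values of all hypergeometric $E$-functions at algebraic points.
\end{abstract}

\section{Introduction}

The class of $E$-functions goes back to Siegel \cite{siegel}. We view $\Qbar$ as a subfield of $\C$. An $E$-function is a series $f(z)=\sum_{n\ge0}a_nz^n/n!\in\Qbar[[z]]$ with the following properties, for some $C>0$:

\smallskip

$(i)$ Some non-zero operator in $\Qbar[z,\frac{d}{dz}]$ annihilates $f$.

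\smallskip

$(ii)$ The conjugates of $a_n$ have modulus at most $C^{n+1}$.

\smallskip

$(iii)$ The numbers $a_0,\ldots,a_n$ have a common denominator at most $C^{n+1}$.

\medskip

The {\em order} of $f$ is the least order of an operator as in $(i)$. Siegel's own growth conditions are weaker. Our results remain valid with them, because the two arithmetic facts we need (Theorem~\ref{thAB}) have been proved in that generality in \cite{lepetit}.

\medskip

The basic examples are the {\em hypergeometric $E$-functions}
$$
\sum_{n=0}^\infty\frac{(a_1)_n\cdots(a_p)_n}{(b_1)_n\cdots(b_q)_n}(cz)^{(q-p)n},
$$
where $q>p\geq 0$, the parameters are rational and $c\in\Qbar^*$. Each of them satisfies an equation
\begin{equation}\label{eqhyp}
P(\theta)y=\lambda z^mQ(\theta)y,\qquad \theta=z\frac{d}{dz},
\end{equation}
in which $\lambda\in\Qbar^*$, the polynomials $P$ and $Q$ are monic with rational roots, and $m=\deg P-\deg Q\geq1$. Let $\calO$ be the ring of holomorphic functions on the Riemann surface of the logarithm. We denote by $\calH\subset\calO$ the $\C$-algebra generated by the solutions of all equations \eqref{eqhyp} and by their derivatives. It contains $e^{\lambda z}$ for $\lambda\in\Qbar$. It also contains $\log z$ and $z^a$ for $a\in\Q$, as one sees by giving $P$ and $Q$ a common double root.

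Siegel \cite[p.~58]{siegellivre} asked whether every $E$-function is a polynomial in $z$ and in hypergeometric $E$-functions. Gorelov \cite{gorelov1} proved that this is true in order at most 2, and he obtained a weakened form of this statement for inhomogeneous equations of order 2 \cite{gorelov2}. Fischler and Rivoal \cite{FRsiegel} showed that a positive answer in general would contradict standard conjectures on periods. Fres\'an and Jossen \cite{FJ} then constructed an $E$-function of order 3 that is transcendental over $\calH$. In this paper we decide, for every $E$-function of order 3, whether it lies in $\calH$.

\medskip

The answer is best stated in terms of differential modules. Let $\calD=\C[z,1/z][\theta]$. By a {\em module} we mean a $\calD$-module that is free of finite rank over $\C[z,1/z]$; this amounts to a linear differential system with no singularity in $\C^*$. Its {\em solutions} are the values of the $\calD$-linear maps from it to $\calO$. We denote by $[m]^*M$ the pull-back of $M$ by $z\mapsto z^m$.

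A module of rank $r$ is {\em admissible} if it is regular singular at $0$ with rational exponents, and has at infinity a basis of formal solutions with entries in $e^{\lambda_j z}z^{a_j}\C((1/z))[\log z]$, where $\lambda_j\in\Qbar$ and $a_j\in\Q$ for $1\le j\le r$. We call $\lambda_1,\ldots,\lambda_r$ its {\em frequencies}. By Andr\'e's theorem \cite{andre}, the module $M_f=\calD f$ is admissible for any $E$-function $f$, and so is every object of the category $\EE$ attached to $E$-functions in \cite{FJ}. As in that paper, we write $M\in\HH$ when all solutions of $M$ lie in $\calH$.

Fres\'an and Jossen proved that if $M\in\HH$ has rank 3 and its Galois group contains ${\rm SL}_3$, then its frequencies are collinear or form an equilateral triangle. They left the following problem open \cite[end of the introduction]{FJ}.

\begin{Question}\label{q1}
What are necessary and sufficient conditions for a simple object of $\EE$ of rank 3 to belong to $\HH$?
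\end{Question}

We answer this question, and we treat non-simple modules as well.

\begin{theo}\label{th1}
Let $M$ be an admissible module of rank 3. If two of its frequencies are equal, then $M\in\HH$. If they are pairwise distinct, then $M\in\HH$ if, and only if, one of the following holds:
\begin{itemize}
\item[$(a)$] $M$ is simple and $M\simeq L\otimes M'$, where $L$ is admissible of rank 1 and $M'$ is equal to $\Sym^2N$, $[2]^*N$ or $[3]^*N$ for some module $N$.
\item[$(b)$] $M$ has two composition factors $L$ and $N$, of ranks 1 and 2, and either $M\simeq L\oplus N$ or $L^\vee\otimes N\simeq[2]^*B$ for some module $B$.
\item[$(c)$] $M$ has three composition factors, and the unipotent radical of its differential Galois group is commutative.
\end{itemize}
If $M\notin\HH$, then some solution of $M$ is transcendental over $\calH$. If moreover $M=M_f$ for an $E$-function $f$, then $f$ itself is transcendental over $\calH$.
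\end{theo}

\begin{Remark*}
The algebra $\calH$ is larger than the one in Siegel's question, since it contains all solutions of \eqref{eqhyp}. Our negative statements therefore apply to Siegel's algebra too. The positive ones concern $\calH$, as in Question~\ref{q1}.
\end{Remark*}

Siegel introduced $E$-functions in order to study their values, so it is natural to ask his question for numbers. Let $\K$ be the field generated by the values at algebraic points of all $E$-functions that lie in $\calH$. It contains $\Qbar$, $e^\alpha$, $J_0(\alpha)$, and more generally the value of any hypergeometric $E$-function at any $\alpha\in\Qbar$.

\begin{Question}\label{q2}
Is every value of an $E$-function at an algebraic point algebraic over $\K$?
\end{Question}

A given number is the value of many $E$-functions: for example, $e^z+(z-1)f(z)$ takes the value $e$ at $1$ whatever $f$ is. The next result shows that such coincidences are rare. In particular, the answer to Question~\ref{q2} is negative.

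\begin{theo}\label{th2}
Let $f$ be an $E$-function that is transcendental over $\calH$. Then there are only finitely many $\alpha\in\Qbar^*$ such that $f(\alpha)$ is algebraic over $\K$. More precisely, the minimal operator of $f$ has a right factor in $\C(z)[\frac d{dz}]$, of positive order, all solutions of which vanish at these points.
\end{theo}

Our criteria apply to very simple functions, for which there is no exceptional point at all.

\begin{theo}\label{th3}
Let $\gamma\in\Qbar\setminus\{0,\pm i\}$, $\beta\in\Qbar\setminus\{0,\pm1\}$, and let $s\geq2$ be an integer. Each of the $E$-functions
\begin{align*}
f_1(z)&=\int_0^ze^{\gamma u}J_0(u)\,du, &
f_2(z)&=\sum_{n=1}^\infty\bigg(\sum_{k=0}^{n-1}\binom{2k}{k}^{-1}\bigg)\frac{z^n}{n!},\\
f_3(z)&=\sum_{n=2}^\infty\bigg(\sum_{k=1}^{n-1}\frac{\beta^k}{k^s}\bigg)\frac{z^n}{n!}, &
f_4(z)&=\sum_{n=0}^\infty\bigg(\sum_{k=0}^n\binom nk^2\binom{n+k}k^2\bigg)\frac{z^n}{n!}
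\end{align*}
is transcendental over $\calH$, and its value at any $\alpha\in\Qbar^*$ is transcendental over $\K$.
\end{theo}

None of these functions is covered by the criterion of \cite{FJ} recalled above. The function $f_2$ satisfies
$$4zy''-(5z+2)y'+(z+2)y=-2,$$
so Siegel's question already has a negative answer for inhomogeneous equations of order 2. The functions $f_3$ were put forward in \cite[\S2.2]{FRsiegel} as likely counter-examples, on the basis of conjectures about ${\rm Li}_s(\beta)$. The function $f_4$ is the exponential generating series of Ap\'ery's numbers.

\medskip

For simple modules we start, as Fres\'an and Jossen do, from Katz's list of hypergeometric Galois groups \cite{katz}. We deduce from it a symmetry of the module itself, and not only of its frequencies. The other cases rest on the vanishing of certain commutators in the Galois Lie algebra. To pass from functions to numbers we use a device of Fischler and Rivoal \cite[\S2]{FRsing}: let the Galois group act on an identity in which $z-\alpha$ has been factored out. A related argument appears in \cite{FRfield}.

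\medskip

In \S\ref{sec2} we obtain one sufficient condition and several necessary conditions for a module of any rank to lie in $\HH$. Theorem~\ref{th1} is deduced from them in \S\ref{sec3}. Values are studied in \S\ref{sec4}, which contains the proofs of Theorems~\ref{th2} and~\ref{th3}.

\section{Modules and hypergeometric equations}\label{sec2}

\subsection{Differential Galois groups}\label{subsec21}

We refer to \cite[Chapters 1--3]{PS} for differential Galois theory. The solutions of a module $M$ generate over $\C(z)$ a Picard-Vessiot field $F_M$, contained in the fraction field of $\calO$. Its Galois group $G_M$ acts faithfully on $V(M)=\Hom_\calD(M,\calO)$. The representations of $G_M$ correspond to the modules obtained from $M$ by sums, tensor products, duals and subquotients.

These operations preserve admissibility. They also preserve $\HH$; for duals, this is because an admissible module of rank 1 is generated by a function $z^ae^{\lambda z}$, which is a unit of $\calH$. An extension of admissible modules is admissible. An admissible module with all frequencies zero is of the form $\theta Y=AY$, where $A$ is a constant matrix with rational eigenvalues. Its solutions are polynomials in $\log z$ and in rational powers of $z$, so it belongs to $\HH$.

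A finite extension of $\C(z)$ contained in $F_M$ is unramified over $\C^*$, so it is of the form $\C(z^{1/d})$. Hence $G_M/G_M^0$ is cyclic, generated by the monodromy around $0$.

\medskip

Let $F$ be the Picard-Vessiot field of an admissible module, $G$ its Galois group, and $\fg$ the Lie algebra of $G$. The elements of $\fg$ are the $\C(z)$-linear derivations of $F$ that commute with $d/dz$. Let $\fn\subset\fg$ be the Lie algebra of the unipotent radical of $G$.

Embed $F$ in the field of formal solutions at infinity. The derivation that multiplies each $e^{\lambda z}$ by $\lambda$, and kills $\C((1/z))$, $z^a$ and $\log z$, induces an element $t\in\fg$. If $F_M\subset F$, then $t$ is diagonalizable on $V(M)$ and its eigenvalues are the frequencies of $M$. We write $\fg_\lambda$ and $\fn_\lambda$ for the eigenspaces of $[t,\cdot\,]$ on $\fg$ and $\fn$ with eigenvalue $\lambda$. The formal monodromy at infinity is an element of $G$ that commutes with $t$ and generates $G/G^0$.

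\begin{lem}\label{lemgen}
Let $M$, $M_1$, $M_2$ be admissible modules with solutions in $F$.
\begin{itemize}
\item[$(i)$] If $M$ is simple with pairwise distinct frequencies, then $V(M)$ is a simple $\fg$-module.
\item[$(ii)$] Let $\mathfrak a$ be either $\fg$ or $[\fg,\fg]$. If $V(M_1)$ and $V(M_2)$ are isomorphic simple $\mathfrak a$-modules, then $M_1\simeq L\otimes M_2$ with $L$ admissible of rank 1. When $\mathfrak a=\fg$, the module $L$ is generated by a rational power of $z$.
\end{itemize}
\end{lem}

\begin{proof}
In $(i)$, a $\fg$-stable subspace is a sum of eigenlines of $t$. It is therefore stable under the formal monodromy, and hence under $G$. In $(ii)$, the space $\Hom_{\mathfrak a}(V(M_2),V(M_1))$ is a representation of $G$ of dimension 1, which defines $L$. If $\mathfrak a=\fg$, it factors through $G/G^0$.
\end{proof}

\begin{lem}\label{lemlift}
Let $\Gamma$ be the Galois group of a module, admissible or not. Any homomorphism of algebraic groups $\Gamma\to{\rm PGL}_n(\C)$ is the projective representation attached to some module $N$ of rank $n$ with trivial determinant. Any other module with this projective representation is of the form $L\otimes N$, with $L$ of rank 1.
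\end{lem}

\begin{proof}
The action of $\Gamma$ on $M_n(\C)$ defines an Azumaya algebra over $\C[z,1/z]$ with a derivation. This ring is principal, and its Brauer group is trivial by Tsen's theorem. So the algebra is $M_n(\C[z,1/z])$, and the derivation is $d/dz+[A,\cdot\,]$ for some matrix $A$ of trace zero. The module defined by $A$, or its dual, is the required $N$. The last assertion holds because two representations with the same projectivization differ by a character.
\end{proof}

\subsection{Katz's theorems}

Recall that the irregularity of a module at infinity is the sum of its slopes. It is a non-negative integer, and it is additive in exact sequences. We shall use the following results of Katz \cite[Theorems 3.7.1 and 3.6]{katz}.

\begin{theo}\label{thkatz}
Let $E$ be a simple module of rank $r$, regular singular at $0$, with irregularity 1 at infinity.
\begin{itemize}
\item[$(i)$] We have $E\simeq\calD/\calD(P(\theta)-\lambda zQ(\theta))$, where $\lambda\in\C^*$ and $P,Q\in\C[X]$ are monic, with $m=\deg P-\deg Q\geq1$. The non-zero slope of $E$ is $1/m$.
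\item[$(ii)$] Assume that the Lie algebra of $G_E$ acts irreducibly on $V(E)$. Then its derived algebra is $\fsl_r$, $\mathfrak{so}_r$ or $\mathfrak{sp}_r$, or else $m=6$ and it is isomorphic to one of
$$\fg_2,\quad\mathfrak{so}_7,\quad\fsl_3,\quad\fsl_2^3,\quad\fsl_2\times\mathfrak{sp}_4,\quad\fsl_2\times\fsl_4,\quad\fsl_3^2,$$
where $\fg_2$ stands for the exceptional algebra.
\end{itemize}
\end{theo}

We call {\em primitive} an admissible module of the form $W=[m]^*E$, with $E$ and $m$ as in $(ii)$. Exactly $m$ of its frequencies are non-zero.

\subsection{A sufficient condition}

\begin{prop}\label{propsuff}
Let $M=[m]^*N$ be an admissible module with exactly $m$ non-zero frequencies, counted with multiplicity. Then $M\in\HH$.
\end{prop}

\begin{proof}
The module $N$ has irregularity 1, so exactly one of its composition factors is irregular. By Theorem~\ref{thkatz}, there are submodules $R\subset R'\subset N$ such that $R$ and $N/R'$ are regular singular and
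$$R'/R\simeq\calD/\calD L_0,\qquad L_0=P(\theta)-\lambda zQ(\theta).$$
The roots of $P$ are exponents at $0$, and those of $Q$ come from the regular part at infinity. Since $M$ is admissible, these roots are rational, $\deg P-\deg Q=m$, and $\lambda$ is algebraic.

Let $\Sigma$ be the set of monic polynomials in $\theta$ with rational roots. The elements of $N$ killed by some member of $\Sigma$ form a submodule $T$, and $\Sigma$ acts injectively on $N/T$. Every element of $R$ or of $N/R'$ is killed by some member of $\Sigma$; in particular $R\subset T$. Congruences below are taken modulo $T$.

Let $e\in R'$ lift the generator of $R'/R$. From $L_0e\equiv0$ we obtain
$$\lambda Q(\theta-1)ze\equiv P(\theta)e\quad\mbox{ and }\quad P(\theta+1)z^{-1}e\equiv\lambda Q(\theta)e.$$
By induction, each $z^ke$ with $k\in\Z$ is sent into $\C[\theta]e+T$ by some member of $\Sigma$. Therefore any $u\in N$ satisfies $Su\equiv Ue$ for some $S\in\Sigma$ and $U\in\C[\theta]$. The greatest common divisor of $S$ and $U$ lies in $\Sigma$ and can be cancelled, so we may assume that $AS+BU=1$ with $A,B\in\C[\theta]$. Then $v=Ae+Bu$ satisfies
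$$Sv\equiv e\quad\mbox{ and }\quad Uv\equiv u.$$
The first congruence gives $S_1\in\Sigma$ such that $v$ is killed by
$$S_1L_0S=S_1(\theta)P(\theta)S(\theta)-\lambda z\,S_1(\theta+1)Q(\theta)S(\theta).$$
After the substitution $z\mapsto z^m$, this is an equation of the form \eqref{eqhyp}. Hence $\varphi(v)(z^m)\in\calH$ for any $\varphi\in V(N)$. The second congruence now shows that $\varphi(u)(z^m)\in\calH$, because $\varphi(T)$ consists of polynomials in $\log z$ and in rational powers of $z$.
\end{proof}

\subsection{Necessary conditions}\label{subsec24}

From now on, $H$ denotes a finite direct sum of modules $\calD/\calD(P(\theta)-\lambda z^mQ(\theta))$ attached to equations \eqref{eqhyp}. The fields $F_H$ form a directed family, whose union is the fraction field of $\calH$. We assume that $F_H\subset F$, and we let $\fk\subset\fg$ be the Lie algebra of ${\rm Gal}(F/F_H)$. It is a $G$-stable ideal, equal to the kernel of the action of $\fg$ on $V(H)$. An element of $F$ is algebraic over $F_H$ if, and only if, it is killed by $\fk$.

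\begin{prop}\label{propnec}
Let $\mu,\nu\in\C$ be such that $\mu$, $\nu$ and $\mu+\nu$ are non-zero.
\begin{itemize}
\item[$(i)$] We have $[\fn_\mu,\fn_\nu]\subset\fk$.
\item[$(ii)$] If $\mu/\nu$ is real and irrational, then $[\fg_\mu,\fg_\nu]\subset\fk$.
\end{itemize}
Assume now that $\fk=0$.
\begin{itemize}
\item[$(iii)$] Any non-trivial simple subquotient of the $\fg$-module $\fn$ is isomorphic to $V(W)$ or to its dual, for some primitive subquotient $W$ of $H$.
\item[$(iv)$] Any homomorphism from $\fg$ onto a simple Lie algebra factors through the image of $\fg$ in $\mathfrak{gl}(V(W))$, for some primitive subquotient $W$ of $H$.
\end{itemize}
\end{prop}

\begin{proof}
Let $V$ be the solution space of one of the summands of $H$. This summand is the pull-back by $z\mapsto z^m$ of a module of irregularity 1, which has a single irregular composition factor $E_0$. We obtain a $G$-stable filtration
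$$0\subset V_1\subset V_2\subset V,\qquad V_2/V_1=V([m]^*E_0).$$
On $V_1$ and on $V/V_2$, the element $t$ acts by $0$ and $\fg$ acts by nilpotent operators.

The group of components of $G_{E_0}$ is cyclic. By Clifford theory, $E_0$ is the direct image by some map $z\mapsto z^d$ of a module $E$ on which the Galois Lie algebra acts irreducibly. Such a direct image preserves the irregularity and divides the slopes by $d$. So $E$ is as in Theorem~\ref{thkatz}$(ii)$, with slope $d/m$. Now $[d]^*E_0$ is the direct sum of the pull-backs of $E$ by the maps $z\mapsto\zeta z$ with $\zeta^d=1$. Therefore $V_2/V_1$ is a direct sum of spaces $V(W)$ with $W$ primitive. In particular, $\fn$ acts by $0$ on $V_2/V_1$.

\medskip

$(i)$ Let $x\in\fn_\mu$ and $y\in\fn_\nu$. They shift the eigenvalues of $t$ by non-zero amounts, so they act by $0$ on $V_1$ and on $V/V_2$, as well as on $V_2/V_1$. Hence $xy$ and $yx$ factor through maps $V/V_2\to V_1$. These maps shift the eigenvalues of $t$ by $\mu+\nu\neq0$, so they vanish.

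$(ii)$ Let $x\in\fg_\mu$ and $y\in\fg_\nu$. If $xy\neq0$ on $V$, then $t$ has three eigenvalues $\kappa$, $\kappa+\nu$, $\kappa+\nu+\mu$ on $V$, which are distinct and collinear. The non-zero eigenvalues of $t$ on $V$ are the $m$-th roots of $\lambda$, so they lie on a circle centered at $0$. Our three points must then be $0$ and two opposite points of this circle, which forces $\mu/\nu\in\Q$. Thus $xy=0$ on $V$, and likewise $yx=0$.

$(iii)$ The image of $\fn$ in $\mathfrak{gl}(V)$ consists of endomorphisms that preserve the filtration and vanish on $V_2/V_1$. The non-trivial composition factors of the $\fg$-module of all such endomorphisms come from $\Hom(V/V_2,V_2/V_1)$ and $\Hom(V_2/V_1,V_1)$. They have the stated form, and $\fn$ embeds in the product of its images.

$(iv)$ Let $\mathfrak a_W$ be the kernel of the action of $\fg$ on $V(W)$, where $W$ runs through the finitely many primitive modules found above. The intersection of these ideals is nilpotent, so it maps to $0$ in a simple quotient $\mathfrak q$. The image of each $\mathfrak a_W$ is $0$ or $\mathfrak q$. If it were always $\mathfrak q$, then the iterated bracket of the $\mathfrak a_W$, which lies in their intersection, would map onto $\mathfrak q$.
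\end{proof}

\section{Proof of Theorem~\ref{th1}}\label{sec3}

\subsection{The conditions are sufficient}

Suppose that all frequencies of an admissible module, with at most one exception, are equal to $\lambda$. After tensoring by $e^{-\lambda z}$, either all frequencies are zero or Proposition~\ref{propsuff} applies with $m=1$. So the module belongs to $\HH$. This proves the first assertion of Theorem~\ref{th1}. It also shows that every admissible module of rank at most 2 belongs to $\HH$. From now on, the frequencies of $M$ are pairwise distinct.

\medskip

Assume $(a)$; then $M'$ is admissible. If $M'=\Sym^2N$, the squares of the local solutions of $N$ at $0$ and at infinity are solutions of $M'$. So $N$ is admissible of rank 2, and $M\in\HH$. If $M'=[m]^*N$ with $m\in\{2,3\}$, the number of non-zero frequencies of $M'$ is 2 or 3. It is also $m$ times the irregularity of $N$. It is therefore equal to $m$, and Proposition~\ref{propsuff} applies.

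\medskip

Assume $(b)$. The split case follows from the case of rank at most 2. Otherwise, after twisting and dualizing if necessary, $M$ is an extension of the trivial module by $[2]^*B=B\oplus zB$. It is obtained by adjoining an element $e$ with $\theta e=b_0+zb_1$, where $b_0,b_1\in B$. Let $M_0$ and $M_1$ be the extensions obtained by adjoining $e_0$ and $e_1$, with
$$\theta e_0=b_0\quad\mbox{ and }\quad(\theta+1)e_1=b_1.$$
Both are pull-backs by $z\mapsto z^2$ with two non-zero frequencies, so they belong to $\HH$. Since $\theta(e_0+ze_1)=b_0+zb_1$, the module $M$ is a subquotient of $M_0\oplus M_1$. Hence $M\in\HH$.

\medskip

Assume $(c)$. The group $G_M$ is triangular, so it is a semi-direct product $D\ltimes U$ with $D$ diagonalizable and $U$ unipotent. As $U$ is commutative, it is a direct sum of $D$-stable lines $U_j$. Each quotient $D\ltimes U_j$ has a representation of dimension 2 that is faithful on $U_j$. Adding characters of $D$, we obtain a faithful representation of $G_M$ that is a sum of representations of dimension at most 2. The corresponding modules are admissible, hence in $\HH$, and so is $M$.

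\subsection{The conditions are necessary}

Let $M$ be admissible of rank 3, with pairwise distinct frequencies. We assume only that its solutions are algebraic over $\calH$, and we prove that $(a)$, $(b)$ or $(c)$ holds. Choose $H$ such that $F=F_MF_H$ is algebraic over $F_H$, so that $\fk=0$. The image $\fn_M$ of $\fn$ in $\mathfrak{gl}(V(M))$ is the Lie algebra of the unipotent radical of $G_M$.

\medskip

{\em Three composition factors.} In a suitable basis of eigenvectors of $t$, the algebra $\fn_M$ consists of strictly triangular matrices. The eigenvalues of $[t,\cdot\,]$ on $\fn_M$ are differences of distinct frequencies, so none of them is zero. The bracket of two eigenvectors with eigenvalues $\mu$ and $\nu$ therefore vanishes if $\mu+\nu=0$. If $\mu+\nu\ne0$, it vanishes by Proposition~\ref{propnec}$(i)$. Thus $(c)$ holds.

\medskip

{\em Two composition factors.} Suppose that $M$ is not isomorphic to $L\oplus N$, and put $N'=L^\vee\otimes N$. Then $G_M$ is not reductive, so $\fn_M$ is a non-zero submodule of $V(N')$ or of its dual. By Lemma~\ref{lemgen}$(i)$, $V(N')$ is a simple $\fg$-module. Proposition~\ref{propnec}$(iii)$ and Lemma~\ref{lemgen}$(ii)$ show that $N'$ is the twist, by some $z^a$, of a primitive module $W=[m]^*E$ of rank 2 or of its dual. Both frequencies of $N'$ are non-zero, so $m=2$. As $z^a$ is itself a pull-back by $z\mapsto z^2$, condition $(b)$ holds.

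\medskip

{\em Simple modules.} By Lemma~\ref{lemgen}$(i)$, $\fg$ acts irreducibly on $V(M)$. The derived algebra of its image is therefore $\mathfrak{so}_3$ or $\fsl_3$.

In the first case, $G_M$ is contained in the normalizer $\C^*\times{\rm SO}_3$ of ${\rm SO}_3\simeq{\rm PGL}_2$. Lemma~\ref{lemlift} gives $M\simeq L\otimes\Sym^2N$ with $\det N$ trivial. Since $L^{\otimes3}\simeq\det M$, the module $L$ is admissible, and $(a)$ holds.

In the second case, Proposition~\ref{propnec}$(iv)$ provides a primitive module $W=[m]^*E$ such that $\fg\to\mathfrak{pgl}(V(M))$ factors through the Lie algebra of $G_W$. Let $\mathfrak s$ be the derived algebra of the latter, and let $\mathfrak f$ be the simple factor of $\mathfrak s$ that maps isomorphically onto $\mathfrak{pgl}(V(M))\simeq\fsl_3$. The groups $G_W$ and $G_E$ have the same Lie algebra, so Theorem~\ref{thkatz}$(ii)$ leaves two possibilities.

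\begin{itemize}
\item The module $W$ has rank 3 and $\mathfrak s=\fsl(V(W))$. Then $V(M)$ is isomorphic to $V(W)$ or to its dual as a $[\fg,\fg]$-module. By Lemma~\ref{lemgen}$(ii)$, $M$ is isomorphic to $L\otimes W$ or to $L\otimes W^\vee$. If $m=1$, two frequencies of $M$ are equal, which is excluded. So $m\in\{2,3\}$ and $(a)$ holds.

\item We have $m=6$, and $\mathfrak s$ is isomorphic to $\fsl_3$ or $\fsl_3^2$. Put $W'=[2]^*E$, so that $W=[3]^*W'$. Then $G_W$ is a normal subgroup of $G_{W'}$, of index 1 or 3. The group of outer automorphisms of $\mathfrak s$ has order 2 or 8, so $G_W$ and $G_{W'}$ have the same image in it. The map $\mathfrak s\to\mathfrak{pgl}(V(M))$ is $G$-equivariant, so $G_W$ preserves $\mathfrak f$ and acts on it by inner automorphisms. The same is therefore true of $G_{W'}$. In other words, the projective representation $G\to{\rm PGL}(V(M))$ factors through $G_W$ and extends to $G_{W'}$. Lemma~\ref{lemlift}, applied to $G_{W'}$, gives a module $N$ with trivial determinant such that $M\simeq L\otimes[3]^*N$. Again $L^{\otimes3}\simeq\det M$, and $(a)$ holds.
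\end{itemize}

Finally, let $M=M_f$ and suppose that $f$ is algebraic over $\calH$. Then $\fk f=0$ for $H$ large enough. The space $V(M_f)$, which we identify with the solution space of the minimal operator of $f$, is spanned by the $G$-orbit of $f$. Since $\fk$ is $G$-stable, it kills $V(M_f)$, and all solutions of $M_f$ are algebraic over $\calH$. The proof of Theorem~\ref{th1} is complete.

\section{Values: proofs of Theorems~\ref{th2} and~\ref{th3}}\label{sec4}

\subsection{From functions to numbers}

The first part of the following theorem is due to Andr\'e \cite[Th\'eor\`emes 4.2 and 4.3]{andre}. The second one is due to Beukers \cite[Proposition 4.1]{beukers}, after Andr\'e had treated the case of rational coefficients.

\begin{theo}\label{thAB}
Let $f$ be an $E$-function. Then $f$ is annihilated by an operator that has no singularity in $\C^*$ and defines an admissible module. If $f(\alpha)=0$ for some $\alpha\in\Qbar^*$, then $f(z)/(z-\alpha)$ is an $E$-function.
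\end{theo}

Given an $E$-function $f$ and a module $H$ as in \S\ref{subsec24}, choose $F$ containing $F_H$ and $V(M_f)$, and put
$$U_H(f)=\fk\, V(M_f).$$
This is a $G$-stable subspace of $V(M_f)$. It does not depend on the choice of $F$, and it decreases when $F_H$ increases. It is therefore equal to a fixed subspace $U(f)$ for all sufficiently large $H$. By the last paragraph of \S\ref{sec3}, we have $U(f)\neq0$ if, and only if, $f$ is transcendental over $\calH$.

To evaluate elements of $\calO$ at $\alpha\in\C^*$, we fix any determination of $\log\alpha$.

\begin{prop}\label{propval}
Let $f$ be an $E$-function and $\alpha\in\Qbar^*$. If $f(\alpha)$ is algebraic over $\K$, then all functions in $U(f)$ vanish at $\alpha$.
\end{prop}

\begin{proof}
The $E$-functions that lie in $\calH$ form a ring, stable under $z\mapsto cz$ for $c\in\Qbar$. So there are $E$-functions $h_0,\ldots,h_d\in\calH$ such that $h_d(\alpha)\neq0$ and $\sum_jh_j(\alpha)f(\alpha)^j=0$. By Theorem~\ref{thAB},
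$$\sum_{j=0}^dh_jf^j=(z-\alpha)g$$
for some $E$-function $g$. Take $H$ so large that $U_H(f)=U(f)$ and $h_0,\ldots,h_d\in F_H$. For $\sigma\in G$, the functions $\sigma f$, $\sigma h_j$, $\sigma g$ satisfy the same linear equations as $f$, $h_j$, $g$. By Theorem~\ref{thAB} again, they are holomorphic at $\alpha$. Therefore
\begin{equation}\label{eqconj}
\sum_{j=0}^d(\sigma h_j)(\alpha)\,(\sigma f)(\alpha)^j=0\qquad\mbox{for all }\sigma\in G.
\end{equation}

Let $\tau\in G^0$ be such that $(\tau h_d)(\alpha)\neq0$, and let $\sigma$ run through ${\rm Gal}(F/F_H)^0$. The field $F_H$ is stable under $\tau$, so $\sigma\tau h_j=\tau h_j$. Eq.~\eqref{eqconj}, applied to $\sigma\tau$, shows that $(\sigma\tau f)(\alpha)$ is a root of a non-zero polynomial that does not depend on $\sigma$. By connectedness, it is constant in $\sigma$. Differentiating, we obtain
$$(x\tau f)(\alpha)=0\qquad\mbox{for all }x\in\fk.$$
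The condition on $\tau$ defines a Zariski open subset of $G^0$ that contains the identity, so this equality holds for all $\tau\in G^0$. The monodromy around $0$ generates $G/G^0$ and fixes $f$. Hence the functions $\tau f$ with $\tau\in G^0$ span $V(M_f)$, and the proposition follows.
\end{proof}

Theorem~\ref{th2} is now immediate. If $f$ is transcendental over $\calH$, the non-zero $G$-stable space $U(f)$ is the solution space of a right factor, of positive order, of the minimal operator of $f$. A common zero of all its solutions is a singularity of this factor, and there are only finitely many of those.

\subsection{Iterated integrals}

\begin{lem}\label{lemiter}
Let $s\geq2$, $\kappa\in\C$, $a,b\in\Q\setminus\Z_{\geq1}$, and let $\mu,\nu\in\Qbar^*$ with $\mu\neq\pm\nu$. Put
$$\omega_1=z^{a-1}e^{\mu z}+\frac\kappa z,\qquad\omega_2=\cdots=\omega_{s-1}=\frac1z,\qquad\omega_s=z^{b-1}e^{\nu z}.$$
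Let $I_0=1$, and let $I_1,\ldots,I_s\in\calO$ satisfy $I_j'=\omega_jI_{j-1}$. Then for any $H$, and any sufficiently large $F$, there exists $c\in\fk$ such that $c(I_s)=1$.
\end{lem}

\begin{proof}
The system $Y_0'=0$, $Y_j'=\omega_jY_{j-1}$ has a lower unitriangular fundamental matrix $\mathsf Y$, whose first column is $(I_0,\ldots,I_s)$. Its subdiagonal entries are primitives of $\omega_1,\ldots,\omega_s$. Let $u$ and $v$ be primitives of $z^{a-1}e^{\mu z}$ and $z^{b-1}e^{\nu z}$. All these functions are solutions of admissible modules, so we may assume that $F$ contains them, together with $\log z$.

Any $x\in\fn$ kills $u'$ and $v'$. Therefore $x(u)$, $x(v)$ and $x(\log z)$ are constants, and $x(\mathsf Y)=\mathsf Y\rho(x)$, where $\rho$ is a homomorphism from $\fn$ to the Lie algebra of strictly lower triangular constant matrices. The subdiagonal of $\rho(x)$ is
\begin{equation}\label{eqsubdiag}
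\big(x(u)+\kappa\, x(\log z),\ x(\log z),\ \ldots,\ x(\log z),\ x(v)\big).
\end{equation}

We claim that $\fn$ does not kill $u$. Otherwise the representation $\C+\C u$ of $G$ is semisimple, and some primitive of $u'$ is of the form $r(z)z^ae^{\mu z}$ with $r\in\C(z)$. Then $r$ is a Laurent polynomial such that $\theta r+ar+\mu zr=1$. Its highest degree must be $-1$, and its lowest degree must then be $-a$. This contradicts $a\notin\Z_{\geq1}$. In the same way $\fn$ does not kill $v$, nor does it kill $\log z$.

Next, $t(u)-\mu u$ is a constant, so $[t,x](u)=-\mu\, x(u)$ for $x\in\fn$. Hence $u$ is killed by $\fn_\lambda$ unless $\lambda=-\mu$. Similarly, $v$ is killed by $\fn_\lambda$ unless $\lambda=-\nu$, and $\log z$ is killed by $\fn_\lambda$ unless $\lambda=0$. Since $-\mu$, $-\nu$ and $0$ are distinct, \eqref{eqsubdiag} provides $x\in\fn_{-\mu}$, $y\in\fn_0$ and $w\in\fn_{-\nu}$ with respective subdiagonals
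$$(1,0,\ldots,0),\qquad(\kappa,1,\ldots,1,0),\qquad(0,\ldots,0,1).$$

Put $c=[w,({\rm ad}\,y)^{s-2}x]$. It belongs to $[\fn_{-\nu},\fn_{-\mu}]$, hence to $\fk$ by Proposition~\ref{propnec}$(i)$. A product of $s$ strictly lower triangular matrices of size $s+1$ is zero outside its lower left corner. The entry in that corner is the product of one subdiagonal entry from each factor, with the first subdiagonal entry coming from the rightmost factor. So the only term that contributes to $\rho(c)$ is $\rho(w)\rho(y)^{s-2}\rho(x)$, and its corner entry is $1$. This gives $c(I_s)=1$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{th3}}

By Proposition~\ref{propval}, it is enough to show that the functions in $U(f_j)$ have no common zero, for $1\leq j\leq4$. Throughout, $H$ is sufficiently large.

\medskip

{\em The function $f_1$.} The module $N$ generated by $f_1'=e^{\gamma z}J_0$ is simple of rank 2, with frequencies $\gamma\pm i$. Suppose that $f_1'$ has a primitive $e^{\gamma z}(pJ_0+zrJ_0')$ in $N$, with $p,r\in\C[z,1/z]$. Using $(zJ_0')'=-zJ_0$, we find $p=-z(r'+\gamma r)$ and
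$$\Big(\frac d{dz}+\gamma\Big)\big(z(r'+\gamma r)\big)+zr=-1.$$
As $\gamma^2+1\neq0$, the highest degree in $r$ is $-1$. If $r_kz^k$ is the lowest term of $r$, the left hand side then contains the non-zero term $k^2r_kz^{k-1}$, which is impossible.

Therefore $M_{f_1}$ is a non-split extension of the trivial module by $N$. Its frequencies $0$, $\gamma+i$, $\gamma-i$ are pairwise distinct. The module $N$ is not a pull-back by $z\mapsto z^2$, since its frequencies are not opposite. By Theorem~\ref{th1}, $f_1$ is transcendental over $\calH$, so $x(f_1)\neq0$ for some $x\in\fk$. As $x(f_1')=0$, this function is a constant. Hence $1\in U(f_1)$.

\medskip

{\em The function $f_2$.} We have $f_2'-f_2=\phi$, where $\phi(z)=\sum_{n\geq0}(z/4)^n/(1/2)_n$ satisfies $4z\phi'-(z+2)\phi=-2$. Thus $I_1=-2z^{-1/2}e^{-z/4}\phi$ and $I_2=-2e^{-z}f_2$ satisfy
$$I_1'=z^{-3/2}e^{-z/4},\qquad I_2'=z^{1/2}e^{-3z/4}I_1.$$
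Lemma~\ref{lemiter} gives $c\in\fk$ with $c(f_2)=-e^z/2$. Hence $e^z\in U(f_2)$.

\medskip

{\em The function $f_3$.} Let $g_j(z)=\sum_{n\geq1}\beta^nz^n/(n^jn!)$. This is $\beta z$ times a hypergeometric $E$-function, and we have
$$g_1'=\frac{e^{\beta z}-1}z,\qquad g_j'=\frac{g_{j-1}}z\quad(j\geq2),\qquad f_3'-f_3=g_s.$$
So $I_s=e^{-z}(f_3+g_s)$ satisfies $I_s'=e^{-z}g_{s-1}/z$. Lemma~\ref{lemiter} applies with $I_j=g_j$ for $1\le j<s$, and with $a=b=0$, $\kappa=-1$, $\mu=\beta$, $\nu=-1$. It gives $c\in\fk$ with $c(f_3)=e^z$. Hence $e^z\in U(f_3)$.

\medskip

{\em The function $f_4$.} Ap\'ery's recurrence shows that $f_4$ is annihilated by
$$\mathcal L=\theta^4-z(34\theta^3+51\theta^2+27\theta+5)+z^2(\theta+1)^2.$$
The module $M=\calD/\calD\mathcal L$ has all its exponents at $0$ equal to $0$. Its frequencies are $0$, $0$, $a=17+12\sqrt2$ and $b=17-12\sqrt2$. The exponents at infinity attached to the frequency $0$ are integers. For $\lambda\in\{a,b\}$, substituting $e^{\lambda z}z^c(1+\cdots)$ in $\mathcal L$ gives $(2c+3)(2\lambda^2-51\lambda+1)=0$, so that $c=-3/2$.

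Let us check that $M$ is simple. The determinant of a composition factor is generated by some $z^ce^{\lambda z}$, and $c\in\Z$ in view of the exponents at $0$. Comparing with the exponents at infinity, we see that $a$ and $b$ occur in the same composition factor. All other factors are then trivial. If there is such a factor, then $\mathcal L$ or its adjoint kills a non-zero Laurent polynomial. Both operators have extreme terms $\theta^4$ and $z^2(\theta+1)^2$, so this polynomial would have lowest degree $0$ and highest degree $-1$. This is absurd.

Thus $M$ is simple and $M=M_{f_4}$. Its monodromy around $0$ is unipotent, so $G_M$ is connected and $V=V(M)$ is a simple $\fg$-module.

Assume that $\fk V=0$. The non-zero eigenvalues of $[t,\cdot\,]$ on $\mathfrak{gl}(V)$ form three pairs $\pm a$, $\pm b$, $\pm(a-b)$. The ratio of two eigenvalues from different pairs is real and irrational. By Proposition~\ref{propnec}$(ii)$, the corresponding eigenspaces of $\fg$ commute on $V$. For each pair $\pm\lambda$, the common kernel of $\fg_\lambda$ and $\fg_{-\lambda}$ in $V$ is therefore $\fg$-stable. This kernel is non-zero: for $\lambda=a$, $b$, $a-b$, it contains the eigenspace of $t$ with eigenvalue $b$, $a$, $0$ respectively. So it is equal to $V$. Hence $\fg$ commutes with $t$ on $V$, which contradicts the simplicity of $V$.

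We conclude that $U(f_4)=V$. Since $\mathcal L$ has no singularity in $\C^*$, its solutions have no common zero. Theorem~\ref{th3} is proved.

\begin{thebibliography}{99}

\bibitem{andre} Y. Andr\'e, S\'eries Gevrey de type arithm\'etique I. Th\'eor\`emes de puret\'e et de dualit\'e, {\em Ann. of Math.} {\bf 151} (2000), 705--740.

\bibitem{beukers} F. Beukers, A refined version of the Siegel-Shidlovskii theorem, {\em Ann. of Math.} {\bf 163} (2006), 369--379.

\bibitem{FRsiegel} S. Fischler and T. Rivoal, On Siegel's problem for $E$-functions, {\em Rend. Semin. Mat. Univ. Padova} {\bf 148} (2022), 83--115; arXiv:1910.06817.

\bibitem{FRsing} S. Fischler and T. Rivoal, On the singularities of differential equations satisfied by $E$-functions, preprint arXiv:2604.20332, 2026.

\bibitem{FRfield} S. Fischler and T. Rivoal, The ring of values of $E$-functions is not a field, preprint arXiv:2610.16603, 2026.

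\bibitem{FJ} J. Fres\'an and P. Jossen, A non-hypergeometric $E$-function, {\em Ann. of Math.} {\bf 194} (2021), 903--942.

\bibitem{gorelov1} V. A. Gorelov, On the Siegel conjecture for second-order homogeneous linear differential equations, {\em Math. Notes} {\bf 75} (2004), 513--529.

\bibitem{gorelov2} V. A. Gorelov, On the weakened Siegel's conjecture, {\em Fundam. Prikl. Mat.} {\bf 11} (2005), no. 6, 33--39.

\bibitem{katz} N. M. Katz, {\em Exponential sums and differential equations}, Annals of Mathematics Studies {\bf 124}, Princeton University Press, 1990.

\bibitem{lepetit} G. Lepetit, Le th\'eor\`eme d'Andr\'e-Chudnovsky-Katz ``au sens large'', {\em North-West. Eur. J. Math.} {\bf 7} (2021), 83--149.

\bibitem{PS} M. van der Put and M. F. Singer, {\em Galois theory of linear differential equations}, Grundlehren der mathematischen Wissenschaften {\bf 328}, Springer, 2003.

\bibitem{siegel} C. L. Siegel, \"Uber einige Anwendungen diophantischer Approximationen, {\em Abh. Preuss. Akad. Wiss., Phys.-Math. Kl.} (1929), no. 1.

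\bibitem{siegellivre} C. L. Siegel, {\em Transcendental numbers}, Annals of Mathematics Studies {\bf 16}, Princeton University Press, 1949.

\end{thebibliography}

\bigskip

\noindent Keywords: $E$-functions, Siegel's problem, Hypergeometric equations, Differential Galois groups.

\bigskip

\noindent MSC 2020: 11J91 (Primary), 33C20, 34M15 (Secondary)

\end{document}
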